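\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[shortlabels]{enumitem}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theo}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemm}[subsection]{Lemma}
\newtheorem{coro}[subsection]{Corollary}
\newtheorem*{mtheo}{Main Theorem}
\theoremstyle{definition}
\newtheorem{defi}[subsection]{Definition}
\newtheorem{rema}[subsection]{Remark}

\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbf R}
\newcommand{\X}{\mathscr X}
\newcommand{\Y}{\mathscr Y}
\newcommand{\U}{\mathscr U}
\newcommand{\m}{\mathfrak m}
\newcommand{\an}{^{\mathrm{an}}}
\newcommand{\gm}{\mathbf G_{\mathrm m}}
\DeclareMathOperator{\Sk}{Sk}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\trdeg}{trdeg}

\title{Semistable reduction along a skeleton}
\author{Claude}
\date{Autonomous unpublished manuscript}

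\begin{document}

\begin{abstract}
We prove that a variety over a complete discretely valued field with perfect residue field acquires, after a finite extension, arbitrarily fine projective birational models that are strictly semistable at the generic point of every stratum of the special fiber. There is no restriction on the dimension or on the residue characteristic. The models are obtained as wild quotients of toroidal schemes, and their dual complexes compute the homotopy type of the Berkovich analytification of a smooth variety.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The general context: semistable models and their skeleta}
Let $K$ be a complete discretely valued field with ring of integers $R$ and perfect residue field, and let $X$ be a smooth projective $K$-variety. The semistable reduction conjecture predicts that, after a finite extension of $K$, the variety $X$ has a projective model $\X$ which is \emph{strictly semistable}: $\X$ is regular and its special fiber is a reduced divisor with simple normal crossings (snc). The dual complex of this divisor then embeds in the Berkovich space $X\an$ as a deformation retract, called the \emph{skeleton} of $\X$ \cite{Ber99}.

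The conjecture holds for curves \cite{DM} and in residue characteristic zero \cite{KKMS}. In general it is open, even if one is allowed to modify $X$ birationally. The usual substitute is a theorem of de Jong \cite{dJ96,dJ97}, which provides a semistable model $\Y$ of an \emph{alteration} of $X$, together with a finite group $G$ such that $\Y/G$ has the function field of $X$, up to a purely inseparable extension. Gabber's modification theorem \cite[Expos\'es VIII and X]{ILO} makes such a quotient toroidal when the action is tame, and the degree of the alteration can be made a power of the residue characteristic \cite{Tem17}. What remains is the wild part of the action, together with inseparability.

Skeleta, on the other hand, exist in every residue characteristic. Berkovich uses quotients by $G$ of skeleta of alterations \cite{Ber99}. Ducros considers preimages of the standard skeleton $S_n\subseteq(\gm^n)\an$, the set of Gauss norms \cite{Duc}. Hrushovski and Loeser construct retractions onto polyhedra without using any model \cite{HL}. These constructions leave open the following problem, which is the part of the conjecture that a skeleton can see. \emph{Do these polyhedra come from semistable models of the function field of $X$ itself?}

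\subsection{Our main result}
If $D$ is a reduced divisor on a normal scheme, a \emph{stratum} of $D$ is an irreducible component of an intersection of one or more components of $D$. To define the skeleton of a model, and to compute with it, one needs the snc condition only at the generic points of the strata. This is the property of dlt pairs used for that purpose in characteristic zero, see \cite{dFKX}. We show that it can always be achieved.

\begin{mtheo}[Semistable setting]
Let $\X_0$ be an integral, flat and projective $R$-scheme with geometrically integral generic fiber. There exist a finite extension $K'$ of $K$, with ring of integers $R'$, a normal projective $R'$-scheme $\X$ and a birational morphism $\X\to\X_0\otimes_RR'$ such that the following hold.
\begin{enumerate}[(1)]
\item The special fiber of $\X$ is reduced and its components are $\Q$-Cartier.
\item Every connected component of an intersection of $r$ distinct components is irreducible, of codimension $r$ in $\X$.
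\item The generic points of all the strata of the special fiber lie in an open subscheme $\U$ of $\X$ which is strictly semistable over $R'$.
\item The map $\U\otimes_{R'}K'\to\X_0\otimes_RK'$ is an open immersion.
\end{enumerate}
\end{mtheo}

Since $\X_0$ is arbitrary, these models are cofinal. For smooth $X$ we deduce in Section~\ref{sec:appl} that the skeleton of $\X$ carries the homotopy type of $X_{K'}\an$. It can moreover be made to contain any given compact subset of a finite union of preimages of $S_n$. In this sense the problem above has a positive answer.

This is not the semistable reduction conjecture itself. We make no claim of regularity on the closed subset $\X\setminus\U$, which contains no stratum. Outside $\U$ the generic fiber is modified and may become singular.

The method also gives a statement with no base extension. It applies for instance to schemes over $\Z$.

\begin{mtheo}[Absolute setting]
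Let $\X_0$ be an integral projective scheme over an excellent Dedekind ring, and let $Z\subsetneq\X_0$ be closed. There exist a projective birational morphism $\X\to\X_0$ with $\X$ normal, and a reduced divisor $D$ on $\X$, such that the following hold.
\begin{enumerate}[(1)]
\item The components of $D$ are $\Q$-Cartier, and the preimage of $Z$ is a union of some of them.
\item Every connected component of an intersection of $r$ distinct components of $D$ is irreducible, of codimension $r$.
\item At the generic point of every stratum of $D$, the scheme $\X$ is regular and $D$ is snc.
\end{enumerate}
\end{mtheo}

Let us compare with what is known. Resolution of singularities holds for arithmetic schemes of dimension at most three \cite{CP}. For varieties over a perfect field, resolution in large characteristic has recently been announced in \cite{PS}, which also reports a formalized proof in arbitrary positive characteristic. We do not use these results, and the theorem announced in \cite{PS} concerns neither mixed characteristic nor semistable reduction. The results closest to ours treat one Abhyankar valuation at a time: they are the local uniformization theorems of Knaf and Kuhlmann \cite{KK} and of Temkin \cite[\S5]{Tem13}. Here a single projective model uniformizes a whole polyhedron of valuations, and this polyhedron is the entire dual complex of the model.

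\subsection{About our proof}
Blowing up $\Y/G$ to uniformize a valuation creates new strata over which one has no control. We therefore perform only toroidal modifications of $\Y$, which leave the skeleton unchanged. The point is that they suffice, however wild the action is. Write $F\subseteq L$ for the function fields of $\X_0$ and of $\Y$.

\subsubsection*{Step 1}
We give a criterion for a subring of a toric local ring to be toric (Proposition~\ref{prop:criterion}). It involves a single monomial valuation with rationally independent weights: its value group and its residue field on $F$ must be realized by monomials and by units of the subring.

\subsubsection*{Step 2}
We reduce this criterion to a numerical inequality (Proposition~\ref{prop:adapted}), using Kuhlmann's theorem that Abhyankar valuations have no defect \cite{Kuh}. The inequality only asks for the existence of enough monomials and units. It is therefore preserved when a cone is shrunk or the base is ramified.

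\subsubsection*{Step 3}
Every total order on the lattice of monomials defines a valuation, usually of higher rank, and the inequality holds on a small cone around that order. The space of orders is compact, so one subdivision works everywhere (Theorem~\ref{theo:uniform}). The technique of combining defectlessness with compactness to obtain uniformity along a skeleton is that of Ducros, Hrushovski, Loeser and Ye \cite[\S5]{DHLY}, who apply it to value groups. We need it for value groups and residue fields together. See also \cite{Duc} and the residually unramified charts of \cite{Tem16}.

\subsubsection*{Step 4}
The cone complex now carries a second integral structure, which comes from $F$. We apply the subdivision theorems of \cite{KKMS} to this structure instead of that of $\Y$. The scheme $\Y$ may become singular, but its quotient becomes regular, or semistable, at the points we want.

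\section{Preliminaries}

In Sections 2 to 4, $S$ is the spectrum of a field or of an excellent Dedekind ring, and $K$ is its function field. Cones are rational, polyhedral and strictly convex.

\subsection{Toric local rings}
Let $M$ be a lattice of rank $r$, let $\sigma\subseteq\mathrm{Hom}(M,\R)$ be a cone of dimension $r$, and set $P=M\cap\sigma^\vee$. Let $(A,\m_A,k)$ be a Noetherian local domain with fraction field $L$, and let $m\mapsto\chi^m$ be a homomorphism $M\to L^\times$. We say that $A$ is \emph{toric} with respect to $(\sigma,M,\chi)$ if $\dim A=r$ and the $\chi^m$, for $m\in P\setminus\{0\}$, belong to $\m_A$ and generate it. This is Kato's logarithmic regularity \cite{Kato} at the generic point of a stratum.

We denote by $\Omega(\sigma)$ the set of total group orders $\preceq$ on $M$ for which every element of $P$ is non-negative. Identifying an order with its set of non-negative elements makes $\Omega(\sigma)$ a closed, hence compact, subset of $\{0,1\}^M$.

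The following lemma is standard for real weights. We include the proof because we need arbitrary orders.

\begin{lemm}\label{lem:expansion}
Let $A$ be toric with respect to $(\sigma,M,\chi)$.
\begin{enumerate}[(1)]
\item Every non-zero $a\in A$ has an \emph{expansion} $a=\sum_{m\in E}u_m\chi^m$, where $E\subseteq P$ is finite and non-empty and the $u_m$ are units of $A$.
\item Let ${\preceq}\in\Omega(\sigma)$. The element $v_\preceq(a)=\min E$ does not depend on the expansion. It defines a valuation of $L$ which dominates $A$, with value group $M$ and residue field $k$.
\end{enumerate}
\end{lemm}

\begin{proof}
Choose a linear form $\ell\colon M\to\Z$ which is positive on $P\setminus\{0\}$. Let $A_n$ be the ideal generated by the $\chi^m$ with $m\in P$ and $\ell(m)\geq n$. There is $c>0$ with $\m_A^n\subseteq A_n\subseteq\m_A^{\lfloor n/c\rfloor}$, so the length of $A/A_n$ has order of growth $n^r$. The ring $\bigoplus A_n/A_{n+1}$ is a graded quotient of the $r$-dimensional domain $k[P]$, and is therefore equal to it. Hence a series $\sum c_m\chi^m$ with coefficients in $A^\times\cup\{0\}$, not all zero, is non-zero in $\widehat A$.

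For an ideal $I$ of the monoid $P$, write $IA$ for the ideal generated by $\chi^I$. By successive approximation in the degree $\ell$, every element of $IA$ is the sum of such a series supported in $I$. It follows that
\begin{equation}\label{eq:notin}
\chi^m\notin IA\quad\text{whenever } m\in P\setminus I.
\end{equation}

(1) Write $a=\sum c_m\chi^m$ in $\widehat A$. Let $I$ be the ideal of $P$ generated by the support, and let $E$ be its finite set of minimal generators. Then $a-\sum_{m\in E}c_m\chi^m$ lies in $\m_AI\widehat A\cap A=\m_AIA$. This gives an expansion indexed by $E$.

(2) For $m\in P$ consider the ideals $I_m=\{m'\in P: m'\succeq m\}$ and $I_m^+=I_m\setminus\{m\}$. By \eqref{eq:notin}, the quotient $I_mA/I_m^+A$ is a line over $k$ with basis $\chi^m$. Thus $\min E$ is the unique $m$ such that $a\in I_mA\setminus I_m^+A$. The graded ring of this filtration is the domain $k[P]$, and the remaining assertions follow.
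\end{proof}

For $w\in\sigma$ we set $v_w(a)=\min_{m\in E}w(m)$. This is a real valuation, since it equals $w\circ v_\preceq$ for any ${\preceq}\in\Omega(\sigma)$ which makes $w$ non-decreasing. If $w$ is injective on $M$, it defines such an order by itself. In that case $v_w$ has value group $w(M)\simeq M$ and residue field $k$.

\subsection{Toroidal schemes and subdivisions}\label{ss:toroidal}
By a \emph{toroidal scheme} $(\Y,D_\Y)$ we mean an integral scheme, projective and dominant over $S$, with a reduced divisor defining a logarithmically regular Zariski log structure. We use the following facts from \cite[\S\S7, 9, 10]{Kato} and \cite{Niz}.

The scheme $\Y$ is normal and has a finite cone complex $\Sigma$, whose rays correspond to the components of $D_\Y$. Each cone $\sigma$ comes with a lattice $M_\sigma$ of linear forms and with a point $\eta_\sigma\in\Y$, the generic point of the corresponding stratum. The ring $A_\sigma=\mathscr O_{\Y,\eta_\sigma}$ is toric with respect to $(\sigma,M_\sigma,\chi)$ for a suitable $\chi$, and we denote its residue field by $k_\sigma$. If $\sigma'$ is a face of $\sigma$, then $\eta_{\sigma'}$ is a generization of $\eta_\sigma$. The valuation $v_w$ depends only on the point $w$ of the complex, and not on the cone used to define it \cite[\S3]{BM}.

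A projective subdivision $\Sigma_1$ of $\Sigma$, or a finite succession of such, defines a toroidal scheme $\Y_{\Sigma_1}$. It comes with a projective morphism to $\Y$ which is an isomorphism outside $D_\Y$. A maximal cone $\tau$ of $\Sigma_1$ has full dimension in a maximal cone $\sigma$ of $\Sigma$. The ring $A_\tau$ then dominates $A_\sigma$, has the same residue field, and is toric with respect to $(\tau,M_\sigma,\chi)$.

We need two combinatorial theorems about a finite cone complex with compatible lattices $(N_\tau)$ of linear forms. Call $\tau$ \emph{unimodular} if the monoid $N_\tau\cap\tau^\vee$ is free.
\begin{enumerate}[(A)]
\item There is a projective subdivision into unimodular cones \cite[Chapters I and II]{KKMS}.
\item Let $h$ be a function which is positive off the origin and whose restriction to each $\tau$ lies in $N_\tau$. There exist an integer $\nu\geq1$ and a projective subdivision with the following property for the lattices $N_\tau+\Z h/\nu$: every cone is unimodular, and $h/\nu$ is the sum of the basis elements of its monoid \cite[Chapter III, Theorem 4.1]{KKMS}.
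\end{enumerate}

\subsection{Galois alterations}\label{ss:alter}
Let $\X_0$ be an integral scheme, projective and dominant over $S$, with function field $F$. A \emph{Galois alteration} of $\X_0$ consists of a generically finite surjective morphism $\Y\to\X_0$, with $\Y$ integral and projective over $S$, and of a finite group $G$ of $\X_0$-automorphisms of $\Y$. One requires that $L^G$ be purely inseparable over $F$, where $L$ is the function field of $\Y$. We use two existence theorems.
\begin{enumerate}[(A),start=3]
\item For every closed $Z\subsetneq\X_0$ there is a Galois alteration such that $\Y$ is regular and the preimage of $Z$ lies in a $G$-stable snc divisor \cite[Theorem 5.13 and Corollary 5.15]{dJ97}.
\item Let $R$ and $\X_0$ be as in the semistable setting. After a finite extension of $K$, there is a Galois alteration of $\X_0$ such that $\Y$ is strictly semistable over $R$, with geometrically integral generic fiber.
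\end{enumerate}
Statement (D) is the equivariant form of de Jong's semistable alteration theorem, see \cite{dJ97} and Gabber's refinement in \cite[\S4.4]{Vid}. In these references $\Y$ is semistable over the integers of a finite extension $K_1$ of $K$, on which the group also acts. To obtain (D), replace $K_1$ by its algebraic closure in $L$, which is unramified over it. Then take $K_1$ as the new ground field and replace $G$ by the subgroup fixing $K_1$.

\subsection{Quotients}\label{ss:quot}
Let $(\Y,G)$ be a Galois alteration of $\X_0$ with $\Y$ normal, and let $\Spec C$ be a $G$-stable affine open subset of $\Y$. Since $L^G$ is purely inseparable over $F$, the ring $C$ is integral over $C\cap F$. By the Artin--Tate lemma, $C\cap F$ is of finite type over $S$ and $C$ is finite over it.

The schemes $\Spec(C\cap F)$ glue to a normal scheme with function field $F$, which we call the \emph{quotient} of $\Y$. The map from $\Y$ to its quotient is finite, its fibers are the $G$-orbits, and $\Y\to\X_0$ factors through it. The quotient is projective over $S$, because the norm of an ample line bundle is ample. Its local ring at the image of a point $y$ is $\mathscr O_{\Y,y}\cap F$, since an element of $F$ which is regular at $y$ is regular along the orbit of $y$. This ring is excellent and has the same dimension as $\mathscr O_{\Y,y}$.

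\subsection{Defect}
For a finite extension $L$ of a valued field $F$ one has the \emph{fundamental inequality} $\sum e_if_i\leq[L:F]$. The sum runs over the extensions of the valuation to $L$, with ramification indices $e_i$ and residue degrees $f_i$. The field $F$ is \emph{defectless} if equality holds for every $L$. Trivially valued fields and fraction fields of excellent discrete valuation rings are defectless. We use the generalized stability theorem \cite[Theorem 1.1]{Kuh}.
\begin{enumerate}[(A),start=5]
\item Let $F$ be a finitely generated valued extension of a defectless field $K$. Assume that $\trdeg(F/K)$ is the sum of the residual transcendence degree and of the rational rank of $v(F^\times)/v(K^\times)$. Then $F$ is defectless.
\end{enumerate}

\section{A criterion for a quotient to be toric}

We begin with a statement in which no group appears.

\begin{prop}\label{prop:criterion}
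Let $A$ be toric with respect to $(\sigma,M,\chi)$, with fraction field $L$. Let $F$ be a subfield of $L$ and set $B=A\cap F$. Assume that $B$ is an excellent normal local ring with $\dim B=\dim A$, and that $A/\m_BA$ is a finite $B$-module.

Let $N\subseteq M$ be a sublattice of finite index, and let $\psi\colon N\to F^\times$ be a homomorphism with $\psi(m)\in A^\times\chi^m$ for all $m$. Assume that for some $w\in\sigma$ which is injective on $M$:
\begin{enumerate}[(a)]
\item $v_w(F^\times)=w(N)$;
\item the residue field of $v_w|_F$ is that of $B$.
\end{enumerate}
Then $B$ is toric with respect to $(\sigma,N,\psi)$.
\end{prop}

\begin{proof}
The $\psi(m)$ with $m\in N\cap P\setminus\{0\}$ lie in $\m_A\cap F=\m_B$. Let $J$ be the ideal they generate in $B$. We have to show that $J=\m_B$.

Let $b\in\m_B$ be non-zero. By Lemma~\ref{lem:expansion}, $v_w(b)=w(m)$ for some $m\in P\setminus\{0\}$. By (a) and the injectivity of $w$, we have $m\in N$. By (b), the residue of $b/\psi(m)$ is that of a unit $u$ of $B$. Thus $b-u\psi(m)$ is an element of $\m_B$ which is congruent to $b$ modulo $J$ and has strictly larger value.

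The set $w(P)$ has only finitely many elements below any given bound. Repeating the process, we find that $b$ is congruent modulo $J$ to elements of $B$ of arbitrarily large value. An element of $A$ of sufficiently large value lies in $\m_A^n$, as one sees on its expansion. Therefore
\begin{equation}\label{eq:approx}
\m_B\subseteq J+(\m_A^n\cap B)\quad\text{for all }n.
\end{equation}

The ring $\widehat B$ is a domain because $B$ is excellent and normal. The ring $\widehat A$ is finite over $\widehat B$ and has the same dimension, so $\widehat B\to\widehat A$ is injective. By the Artin--Rees lemma, $\m_A^n\cap B\subseteq\m_B^2$ for large $n$. Hence $\m_B=J+\m_B^2$ by \eqref{eq:approx}, and Nakayama's lemma gives $\m_B=J$.
\end{proof}

\subsection{Notation}\label{ss:notation}
We now fix a Galois alteration $(\Y,G)$ of $\X_0$, with function fields $F\subseteq L$. We also fix a $G$-stable divisor $D_\Y$ which makes $\Y$ toroidal, with complex $\Sigma$.

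A $G$-stable subdivision of $\Sigma$ as in \ref{ss:toroidal} is called \emph{strict} if each of its cones injects into the orbit space of $G$. Its quotient by $G$ is then a cone complex, and every projective subdivision of the quotient pulls back to a strict subdivision.

For a maximal cone $\tau$ of a strict subdivision, we set $B_\tau=A_\tau\cap F$. We denote by $\kappa_\tau\subseteq k_\tau$ the residue field of $B_\tau$, and by $c(\tau)$ the cardinality of the $G$-orbit of $\tau$. By \ref{ss:quot}, the pair $B_\tau\subseteq A_\tau$ satisfies the assumptions of the first paragraph of Proposition~\ref{prop:criterion}.

\begin{defi}
Let $N$ be a sublattice of finite index of $M_\tau$. We say that $\tau$ is \emph{adapted with lattice $N$} if there is a homomorphism $\psi\colon N\to F^\times$ with $\psi(m)\in A_\tau^\times\chi^m$ for all $m$, and if
\begin{equation}\label{eq:adapted}
c(\tau)\,[M_\tau:N]\,[k_\tau:\kappa_\tau]\leq[L:F].
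\end{equation}
\end{defi}

\begin{rema}\label{rem:shrink}
Let $\tau'\subseteq\tau$ be a maximal cone of a finer strict subdivision. The ring $A_{\tau'}$ dominates $A_\tau$ and has the same residue field. Moreover $c(\tau')=c(\tau)$, because the stabilizer of $\tau$ fixes $\tau$ pointwise. Hence if $\tau$ is adapted with lattice $N$, so is $\tau'$.
\end{rema}

\begin{prop}\label{prop:adapted}
Assume that $\tau$ is adapted with lattice $N$. Then $B_\tau$ is toric with respect to $(\tau,N,\psi)$. For every $w\in\tau$, the restriction of $v_w$ to $F$ is the monomial valuation of $B_\tau$ of weight $w$. In particular $v_w(F^\times)=w(N)$.
\end{prop}

\begin{proof}
Choose $w\in\tau$ injective on $M_\tau$. Write $v_w(F^\times)=w(N_w)$ with $N_w\subseteq M_\tau$, and let $\kappa_w$ be the residue field of $v_w|_F$. We have
\begin{equation}\label{eq:incl}
N\subseteq N_w\subseteq M_\tau,\qquad \kappa_\tau\subseteq\kappa_w\subseteq k_\tau.
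\end{equation}

We first check that $(F,v_w)$ is defectless. Let $s\in S$ be the image of $\eta_\tau$. The restriction of $v_w$ to $K$ has valuation ring $\mathscr O_{S,s}$. It is therefore defectless, of rational rank $\dim\mathscr O_{S,s}$. Since $S$ is excellent, the dimension formula gives
\[
\trdeg(L/K)=\trdeg(k_\tau/k(s))+\operatorname{rank}M_\tau-\dim\mathscr O_{S,s}.
\]
This is the hypothesis of (E) for $L$. It also holds for $F$, over which $L$ is finite. So $(F,v_w)$ is defectless.

Next we count the extensions of $v_w|_F$ to $L$. They are the $G$-conjugates of $v_w$, since $L^G$ is purely inseparable over $F$. An element of $G$ which fixes $v_w$ fixes its center $\eta_\tau$. Conversely, an element which fixes $\eta_\tau$ acts trivially on $\tau$ by strictness. It thus multiplies each $\chi^m$ by a unit of $A_\tau$. So it preserves the exponents of any expansion, and it fixes $v_w$. There are therefore exactly $c(\tau)$ extensions, and
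\[
[L:F]=c(\tau)\,[M_\tau:N_w]\,[k_\tau:\kappa_w].
\]
Comparing with \eqref{eq:adapted} and \eqref{eq:incl}, we get $N_w=N$ and $\kappa_w=\kappa_\tau$. By Proposition~\ref{prop:criterion}, the ring $B_\tau$ is toric.

Finally, an expansion in $B_\tau$ is also an expansion in $A_\tau$, with the same exponents. This gives the assertions about an arbitrary $w\in\tau$.
\end{proof}

\section{Uniformity along the cone complex}

We keep the notation of \ref{ss:notation}. We call $f\in L^\times$ \emph{monomial on $\tau$} if $f\in A_\tau^\times\chi^m$ for some $m\in M_\tau$.

\begin{lemm}\label{lem:spread}
Let $\sigma$ be a maximal cone of a strict subdivision, let ${\preceq}\in\Omega(\sigma)$ and let $f\in L^\times$. There is a finite set $T\subseteq M_\sigma$ of $\preceq$-non-negative elements with the following property. For every maximal cone $\tau\subseteq\sigma$ of a finer subdivision with $T\subseteq\tau^\vee$, the element $u=f\chi^{-v_\preceq(f)}$ is a unit of $A_\tau$, and its class in $k_\tau=k_\sigma$ is its residue for $v_\preceq$.
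\end{lemm}

\begin{proof}
Writing $f$ as a fraction, we may assume that $f\in A_\sigma$. Take an expansion $f=\sum_{m\in E}u_m\chi^m$. Set $m_0=\min E$ and $T=\{m-m_0:m\in E\}$. If $T\subseteq\tau^\vee$, then $\chi^{m-m_0}$ lies in the maximal ideal of $A_\tau$ for every $m\in E\setminus\{m_0\}$. So $u$ is congruent to $u_{m_0}$, both in $A_\tau$ and in the valuation ring of $v_\preceq$.
\end{proof}

\begin{theo}\label{theo:uniform}
Assume that $\Y$ is regular and $D_\Y$ is snc. Let $\Phi$ be a finite subset of $F^\times$. There is a strict subdivision $\Sigma_1$ of $\Sigma$ such that the following hold.
\begin{enumerate}[(1)]
\item Every maximal cone $\tau$ of $\Sigma_1$ is adapted, with some lattice $N_\tau$.
\item Every element of $\Phi$ is monomial on every maximal cone of $\Sigma_1$.
\item The lattices $N_\tau$ induce the same lattice on any common face, and they are permuted by $G$. They thus define an integral structure on $\Sigma_1/G$.
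\end{enumerate}
\end{theo}

\begin{proof}
The barycentric subdivision $\Sigma_0$ of $\Sigma$ is obtained by successively blowing up the strata. It is simplicial. It is also strict, because the rays of one of its cones are the barycenters of cones of $\Sigma$ of distinct dimensions. Fix a maximal cone $\sigma$ of $\Sigma_0$.

Let ${\preceq}\in\Omega(\sigma)$. Denote by $N_\preceq\subseteq M_\sigma$ and $\kappa_\preceq\subseteq k_\sigma$ the value group and the residue field of $v_\preceq|_F$. The $G$-conjugates of $v_\preceq$ all extend $v_\preceq|_F$, with the same ramification index and the same residue degree. There are at least $c(\sigma)$ of them, since their centers run through the orbit of $\eta_\sigma$. The fundamental inequality gives
\begin{equation}\label{eq:order}
c(\sigma)\,[M_\sigma:N_\preceq]\,[k_\sigma:\kappa_\preceq]\leq[L:F].
\end{equation}

Choose $f_1,\ldots,f_r\in F^\times$ whose values form a basis of $N_\preceq$. Let $s\in S$ be the image of $\eta_\sigma$. The field $\kappa_\preceq$ is finitely generated over $k(s)$, being a subextension of $k_\sigma$. Choose $g_1,\ldots,g_t\in F^\times$ of value zero whose residues generate it. Let $T_\preceq$ be the union of the finite sets given by Lemma~\ref{lem:spread} for the $f_i$, the $g_j$ and the elements of $\Phi$.

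Suppose that $\tau\subseteq\sigma$ is a maximal cone of a strict subdivision refining $\Sigma_0$, and that $T_\preceq\subseteq\tau^\vee$. The elements of $\Phi$ are monomial on $\tau$. The $f_i$ define a homomorphism $\psi\colon N_\preceq\to F^\times$ of the required form. The $g_j$ are units of $B_\tau$ with the prescribed residues, so $\kappa_\preceq\subseteq\kappa_\tau$. By \eqref{eq:order}, the cone $\tau$ is adapted with lattice $N_\preceq$.

The orders for which all elements of $T_\preceq$ are non-negative form an open neighborhood of $\preceq$ in $\Omega(\sigma)$. By compactness, finitely many of these neighborhoods cover $\Omega(\sigma)$. Let $T_1,\ldots,T_q$ be the corresponding finite sets, and let $T(\sigma)$ be their union.

Let $\tau\subseteq\sigma$ be a cone of full dimension on which each element of $T(\sigma)$ is either non-negative or non-positive. Choose $w\in\tau$ injective on $M_\sigma$. The order defined by $w$ lies in one of our neighborhoods. So for some $i$, the form $w$ is positive on $T_i\setminus\{0\}$, and therefore $T_i\subseteq\tau^\vee$.

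For (1) and (2) it thus suffices to find a strict subdivision refining $\Sigma_0$ on whose cones no element of any $T(\sigma)$ changes sign. The complex $\Sigma_0/G$ is simplicial and $\sigma$ embeds in it. Each $m\in T(\sigma)$ therefore extends to a function $\widetilde m$ on $\Sigma_0/G$ which is rational linear on each cone and vanishes on the rays outside $\sigma$. The function
\[
\sum_\sigma\sum_{m\in T(\sigma)}\min(0,\widetilde m)
\]
is continuous, and it is concave and piecewise linear on each cone. Its domains of linearity form a projective subdivision of $\Sigma_0/G$. We take for $\Sigma_1$ its pull-back.

It remains to prove (3). By Proposition~\ref{prop:adapted}, a point $w$ of a maximal cone $\tau$ takes integer values on $N_\tau$ if and only if $v_w(F^\times)\subseteq\Z$. This condition does not involve $\tau$ and is $G$-invariant. The lattice induced on a face is determined by the integral points of that face, so (3) follows.
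\end{proof}

\section{The main theorem}

We first record what a unimodular subdivision gives on the quotient.

\begin{lemm}\label{lem:global}
In the situation of \ref{ss:notation}, let $\Sigma_2$ be a strict subdivision. Assume that every maximal cone $\tau$ of $\Sigma_2$ is adapted with a lattice $N_\tau$ for which it is unimodular. Let $\X$ be the quotient of $\Y_{\Sigma_2}$, and let $D$ be the image of the toroidal boundary.
\begin{enumerate}[(1)]
\item The components of $D$ are $\Q$-Cartier.
\item Every connected component of an intersection of $r$ distinct components of $D$ is irreducible, of codimension $r$.
\item At the generic point of every stratum of $D$, the scheme $\X$ is regular and $D$ is snc.
\end{enumerate}
\end{lemm}

\begin{proof}
The complex $\Sigma_2$ is simplicial, and the components of $D$ correspond to the $G$-orbits of its rays.

(1) Let $E$ be a component of $D$. There is a function, integral linear on each cone, which is positive on the rays above $E$ and zero on the others. It defines an effective Cartier divisor on $\Y_{\Sigma_2}$ whose support is the preimage of $E$. The norm of this divisor is a Cartier divisor on $\X$, and it is a positive multiple of $E$.

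(2) Let $E_1,\ldots,E_r$ be distinct components. A point of $\Y_{\Sigma_2}$ maps to their intersection if and only if its cone has a ray above each $E_i$. By strictness the cone then has exactly one ray above each $E_i$, and these $r$ rays span a unique face. Hence the preimage of $E_1\cap\dots\cap E_r$ is the disjoint union of the closures of the points $\eta_\rho$, where $\rho$ runs through the $r$-dimensional cones having one ray above each $E_i$. These closures are permuted by $G$. Their images in $\X$ are therefore equal or disjoint, and they are irreducible of codimension $r$.

(3) By the proof of (2), the generic point of a stratum is a generization of the image $x_\tau$ of $\eta_\tau$ for some maximal cone $\tau$. It is enough to treat $x_\tau$. Let $e_1,\ldots,e_r$ be the basis of the monoid $N_\tau\cap\tau^\vee$. By Proposition~\ref{prop:adapted}, the maximal ideal of the $r$-dimensional ring $\mathscr O_{\X,x_\tau}=B_\tau$ is generated by $\psi(e_1),\ldots,\psi(e_r)$. So $B_\tau$ is regular and these elements form a regular system of parameters.

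The form $e_1+\dots+e_r$ is positive on every ray of $\tau$. Hence $\psi(e_1)\cdots\psi(e_r)$ cuts out the toroidal boundary in $\Spec A_\tau$, as a set. Since $\Spec A_\tau\to\Spec B_\tau$ is surjective, this product cuts out $D$ in $\Spec B_\tau$.
\end{proof}

\subsection{Proof in the absolute setting}
If $\X_0$ does not dominate the base, we replace the base by the residue field of its image. After blowing up $Z$, we may assume that $Z$ is the support of a Cartier divisor. Take a Galois alteration as in (C), and a subdivision $\Sigma_1$ as in Theorem~\ref{theo:uniform}.

Apply (A) to $\Sigma_1/G$ with the lattices $N_\tau$, and pull the result back to a strict subdivision $\Sigma_2$. It is also a projective subdivision for the lattices $M_\tau$, which contain the $N_\tau$ with finite index. By Remark~\ref{rem:shrink}, its maximal cones are adapted with the lattices for which they are unimodular. Lemma~\ref{lem:global} now gives the theorem. Indeed, the preimage of $Z$ is a divisor contained in $D$, hence a union of components of $D$. \qed

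\subsection{Proof in the semistable setting}\label{ss:proofss}
After a finite extension of $K$, we take a Galois alteration $(\Y,G)$ as in (D), with $D_\Y$ the special fiber. Let $\pi$ be a uniformizer of $R$, and let $h$ be the function $w\mapsto v_w(\pi)$ on $\Sigma$. On each cone $\sigma$, it is the sum of the basis elements of $M_\sigma\cap\sigma^\vee$. We normalize $\chi$ so that $\chi^h=\pi$.

Choose a smooth dense open subset $U_0$ of the generic fiber of $\X_0$ over which $\Y$ is finite. For each maximal cone $\sigma$ of $\Sigma$, choose an affine neighborhood $V_\sigma\subseteq\X_0$ of the image of $\eta_\sigma$. Choose also a non-zero function $f_\sigma$ on $V_\sigma$ which vanishes on $V_\sigma\setminus U_0$. Let $\Sigma_1$ and $(N_\tau)$ be given by Theorem~\ref{theo:uniform}, with $\Phi$ the set of the $f_\sigma$.

Since $\pi\in F$, Proposition~\ref{prop:adapted} shows that $h\in N_\tau$ for every $\tau$. We may thus apply (B) to $\Sigma_1/G$, the lattices $N_\tau$ and the function $h$. We obtain an integer $\nu$ and, by pull-back, a strict subdivision $\Sigma_2$. Set
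\[
R'=R[\pi']/(\pi'^{\,\nu}-\pi),\qquad K'=\operatorname{Frac}R',\qquad \Y'=\Y\otimes_RR'.
\]

By geometric integrality, $L'=L\otimes_KK'$ and $F'=F\otimes_KK'$ are fields, and $[L':F']=[L:F]$. The pair $(\Y',G)$ is a Galois alteration of $\X_0\otimes_RR'$. Locally along its special fiber, $\Y'$ is smooth over $R'[t_1,\ldots,t_r]/(t_1\cdots t_r-\pi'^{\,\nu})$. It is therefore toroidal, with the same special fiber and the same complex as $\Y$. Its lattices are $M'_\sigma=M_\sigma+\Z h/\nu$, with $\chi^{h/\nu}=\pi'$.

Let $\tau$ be a maximal cone of $\Sigma_2$. By Remark~\ref{rem:shrink} it is adapted for $\Y$, with the lattice $N$ of the cone of $\Sigma_1$ containing it. We claim that it is adapted for $\Y'$, with lattice $N'=N+\Z h/\nu$.

The local ring $A'_\tau$ of $\Y'_{\Sigma_2}$ dominates $A_\tau$ and has the same residue field. The residue field of $B'_\tau=A'_\tau\cap F'$ contains $\kappa_\tau$. The map $M_\tau/N\to M'_\tau/N'$ is surjective, and $c(\tau)$ is unchanged. Thus the left-hand side of \eqref{eq:adapted} does not increase, while the right-hand side stays the same. Finally, every element of $N'$ is the exponent of some $\psi(m)\pi'^{\,j}\in F'^\times$. Choosing such elements for a basis of $N'$ gives the required homomorphism $\psi'$, which proves the claim.

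Let $\X$ be the quotient of $\Y'_{\Sigma_2}$. By (B), each $\tau$ is unimodular for $N'$, so Lemma~\ref{lem:global} applies. Moreover $h/\nu=e_1+\dots+e_r$, where the $e_i$ form the basis of $N'\cap\tau^\vee$. Hence
\[
\pi'=u\,\psi'(e_1)\cdots\psi'(e_r)\quad\text{with }u\in(A'_\tau)^\times\cap F'=(B'_\tau)^\times.
\]
The special fiber is therefore reduced and snc at each point $x_\tau$. By excellence, $\X$ is strictly semistable on an open set $\U$ containing all the $x_\tau$, hence the generic points of all strata.

In particular the special fiber is generically reduced. It has no embedded points, being a Cartier divisor on a normal scheme, so it is reduced. This proves (1), (2) and (3).

For (4), let $\sigma$ be the maximal cone of $\Sigma$ containing $\tau$. The function $f_\sigma$ is monomial on $\tau$, so its divisor is vertical near $x_\tau$. After shrinking $\U$ around the points $x_\tau$, its generic fiber maps to $U_0\otimes_KK'$. Above this smooth scheme, $\X$ is finite and birational, hence maps isomorphically onto it. \qed

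\section{Applications to Berkovich skeleta}\label{sec:appl}

\subsection{The skeleton of $\X$}
Let $\X$ and $\U$ be the schemes constructed in \ref{ss:proofss}, and write $\X_{K'}$ for the generic fiber. We define $\Sk(\X)\subseteq\X_{K'}\an$ to be the Berkovich skeleton of the strictly semistable scheme $\U$. It consists of the monomial valuations at the generic points of the strata, normalized so as to extend the valuation of $K'$. The strata of $\U$ correspond bijectively to those of $\X$. Hence $\Sk(\X)$ is a copy of the whole dual complex of the special fiber of $\X$.

\begin{prop}\label{prop:retract}
For every dense Zariski-open subset $U$ of $\X_{K'}$, the skeleton $\Sk(\X)$ is a strong deformation retract of $U\an$.
\end{prop}

\begin{proof}
Let $Y'$ be the generic fiber of $\Y'$. It is also the generic fiber of $\Y'_{\Sigma_2}$. The map $Y'\to\X_{K'}$ is the quotient by $G$ followed by a finite radicial surjection. It therefore identifies the compact space $\X_{K'}\an$ with the topological quotient $(Y')\an/G$. By Proposition~\ref{prop:adapted}, it sends the skeleton of $\Y'$ onto $\Sk(\X)$.

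The formal completion of $\Y'$ is non-degenerate and polystable. By \cite[Theorem 5.2]{Ber99}, there is a strong deformation retraction $(y,t)\mapsto y_t$ of $(Y')\an$ onto its skeleton. This retraction commutes with the $R'$-automorphisms of $\Y'$, and it satisfies $|f(y)|\leq|f(y_t)|$ for local functions $f$ on the model. It thus commutes with $G$ and preserves the preimage of $U\an$, so it descends to $U\an$.
\end{proof}

\begin{coro}
Let $X$ be a smooth, projective and geometrically connected $K$-variety of dimension $n$. Let $\varphi_1,\ldots,\varphi_q$ be generically finite rational maps from $X$ to $\gm^n$, and let $C$ be a compact subset of $\bigcup_j\varphi_j^{-1}(S_n)$. One can choose $K'$ and $\X$, with a birational morphism $\X_{K'}\to X_{K'}$, such that the following hold.
\begin{enumerate}[(1)]
\item The inclusion $\Sk(\X)\hookrightarrow X_{K'}\an$ is a homotopy equivalence.
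\item The skeleton $\Sk(\X)$ contains the preimage of $C$ in $X_{K'}\an$.
\item The skeleton $\Sk(\X)$ is that of a separated, strictly semistable, not necessarily proper $R'$-scheme whose generic fiber is $X_{K'}$ itself.
\end{enumerate}
\end{coro}

\begin{proof}
Normalize valuations by $v(\pi)=1$, where $\pi$ is a uniformizer of $K$. The points of $C$ are valuations of the function field of $X$. By compactness, there is an integer $c$ such that $|v(f)|<c$ for all $v\in C$ and all coordinates $f$ of the $\varphi_j$.

Take a projective model of $X$ and blow it up so that all the fractional ideals $(f,\pi^c)$ and $(f,\pi^{-c})$ become invertible. We apply the Main Theorem to the resulting scheme $\X_0$. The invertible fractional ideal $(f,\pi^c)(f,\pi^{-c})^{-1}$ is trivial on the generic fiber. It therefore defines a vertical Cartier divisor $H_f$ on $\X$, and $v(H_f)=v(f)+c$ whenever $|v(f)|<c$.

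(1) Let $U$ be a dense open subset of $X_{K'}$ over which $\X_{K'}\to X_{K'}$ is an isomorphism. Since $X$ is smooth, $X_{K'}\an$ retracts onto a set of Zariski-generic points by a homotopy that preserves Zariski-open subsets \cite[Theorem 11.1.1 and Chapters 12 and 14]{HL}. So $U\an\hookrightarrow X_{K'}\an$ is a homotopy equivalence. We conclude by Proposition~\ref{prop:retract}.

(2) Write $\varphi_j=(f_1,\ldots,f_n)$. Let $W$ be the set of points $v\in X_{K'}\an$ lying over $S_n$ and satisfying $|v(f_i)|<c$ for all $i$. It suffices to prove that $W\subseteq\Sk(\X)$.

Let $v\in W$, and assume first that $1,v(f_1),\ldots,v(f_n)$ are linearly independent over $\Q$. The values of $v$ on vertical Cartier divisors then span a $\Q$-vector space of dimension at least $n+1$. The components of the special fiber are $\Q$-Cartier, so at least $n+1$ of them pass through the center $\xi$ of $v$ on $\X$. By the Main Theorem there are exactly $n+1$ of them, the point $\xi$ is a stratum, and their local equations form a regular system of parameters at $\xi$. These parameters have linearly independent values. The terms of an expansion therefore have distinct values, so $v$ is monomial and belongs to $\Sk(\X)$.

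The map $\varphi_j$ is finite and flat over a dense open subset of $\gm^n$, so its analytification is open there \cite[Proposition 3.2.7]{Ber93}. The points just considered are thus dense in $W$. Since $\Sk(\X)$ is compact, it contains $W$.

(3) Glue $\U$ and $X_{K'}$ along $\U\otimes_{R'}K'$, which is open in both by assertion (4) of the Main Theorem. The resulting scheme is separated, because the graph of $\U\otimes_{R'}K'\to X_{K'}$ is closed in $\U\times_{R'}X_{K'}$. It is strictly semistable and has the same skeleton as $\U$.
\end{proof}

\begin{thebibliography}{DHLY}

\bibitem[Ber93]{Ber93} V. G. Berkovich, \emph{\'Etale cohomology for non-Archimedean analytic spaces}, Publ. Math. IH\'ES \textbf{78} (1993).

\bibitem[Ber99]{Ber99} V. G. Berkovich, \emph{Smooth $p$-adic analytic spaces are locally contractible}, Invent. Math. \textbf{137} (1999).

\bibitem[BM]{BM} M. Brown and E. Mazzon, \emph{The essential skeleton of a product of degenerations}, Compos. Math. \textbf{155} (2019).

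\bibitem[CP]{CP} V. Cossart and O. Piltant, \emph{Resolution of singularities of arithmetical threefolds}, J. Algebra \textbf{529} (2019).

\bibitem[dFKX]{dFKX} T. de Fernex, J. Koll\'ar and C. Xu, \emph{The dual complex of singularities}, Adv. Stud. Pure Math. \textbf{74} (2017).

\bibitem[dJ96]{dJ96} A. J. de Jong, \emph{Smoothness, semi-stability and alterations}, Publ. Math. IH\'ES \textbf{83} (1996).

\bibitem[dJ97]{dJ97} A. J. de Jong, \emph{Families of curves and alterations}, Ann. Inst. Fourier \textbf{47} (1997).

\bibitem[DM]{DM} P. Deligne and D. Mumford, \emph{The irreducibility of the space of curves of given genus}, Publ. Math. IH\'ES \textbf{36} (1969).

\bibitem[Duc]{Duc} A. Ducros, \emph{Espaces de Berkovich, polytopes, squelettes et mod\`eles}, Confluentes Math. \textbf{4} (2012).

\bibitem[DHLY]{DHLY} A. Ducros, E. Hrushovski, F. Loeser and J. Ye, \emph{Tropical functions on a skeleton}, arXiv preprint (2022).

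\bibitem[HL]{HL} E. Hrushovski and F. Loeser, \emph{Non-archimedean tame topology and stably dominated types}, Ann. of Math. Stud. \textbf{192} (2016).

\bibitem[ILO]{ILO} L. Illusie, Y. Laszlo and F. Orgogozo (eds.), \emph{Travaux de Gabber sur l'uniformisation locale et la cohomologie \'etale des sch\'emas quasi-excellents}, Ast\'erisque \textbf{363--364} (2014).

\bibitem[Kat]{Kato} K. Kato, \emph{Toric singularities}, Amer. J. Math. \textbf{116} (1994).

\bibitem[KKMS]{KKMS} G. Kempf, F. Knudsen, D. Mumford and B. Saint-Donat, \emph{Toroidal embeddings I}, Lecture Notes in Math. \textbf{339} (1973).

\bibitem[KK]{KK} H. Knaf and F.-V. Kuhlmann, \emph{Abhyankar places admit local uniformization in any characteristic}, Ann. Sci. \'Ecole Norm. Sup. \textbf{38} (2005).

\bibitem[Kuh]{Kuh} F.-V. Kuhlmann, \emph{Elimination of ramification I: the generalized stability theorem}, Trans. Amer. Math. Soc. \textbf{362} (2010).

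\bibitem[Niz]{Niz} W. Nizio\l, \emph{Toric singularities: log-blow-ups and global resolutions}, J. Algebraic Geom. \textbf{15} (2006).

\bibitem[PS]{PS} A. Perry and S. Schreieder, \emph{Resolution of singularities in large characteristic}, in Report on the first Jane Street Math+AI Workshop, arXiv:2612.50916.

\bibitem[Tem13]{Tem13} M. Temkin, \emph{Inseparable local uniformization}, J. Algebra \textbf{373} (2013).

\bibitem[Tem16]{Tem16} M. Temkin, \emph{Metrization of differential pluriforms on Berkovich analytic spaces}, in Nonarchimedean and tropical geometry, Springer (2016); arXiv:1410.3079.

\bibitem[Tem17]{Tem17} M. Temkin, \emph{Tame distillation and desingularization by $p$-alterations}, Ann. of Math. \textbf{186} (2017).

\bibitem[Vid]{Vid} I. Vidal, \emph{Th\'eorie de Brauer et conducteur de Swan}, J. Algebraic Geom. \textbf{13} (2004).

\end{thebibliography}

\end{document}
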